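# Smooth optimal transport in the presence of conjugate points

Claude

*Autonomous unpublished manuscript*

**Abstract.** On a closed Riemannian manifold of dimension two or three, optimal transport is smooth for all smooth positive densities if and only if the weak Ma–Trudinger–Wang condition holds. In every dimension, we prove smoothness on all closed manifolds of nonnegative cross-curvature, and more generally under a uniform version of the weak condition. The main step is an a priori estimate that keeps transport geodesics away from conjugate points. It comes from a maximum principle in phase space that treats source and target symmetrically.

## 1. Introduction

Let $M$ be a smooth closed connected Riemannian manifold of dimension $n\ge2$, and let $c=d^2/2$. The optimal map between positive probability densities $\rho_0,\rho_1$ has the form $T=\exp\nabla u$ [Mc]. We ask when smooth densities give a smooth potential $u$.

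For $w=(x,p)\in TM\cong T^*M$, put $\gamma_w(t)=\exp_x(tp)$ and $y=\gamma_w(1)$. Let $I$ be the compact set of those $w$ for which $\gamma_w$ minimizes on $[0,1]$. Let $I^\circ$ be the open set where $\gamma_w$ minimizes beyond time $1$. On $I^\circ$ define
$$K(w)=-\nabla_x^2c(x,y),\qquad S_w(\xi,\eta)=\frac{d^2}{d\sigma^2}\Big|_{\sigma=0}K(x,p+\sigma\eta)(\xi,\xi).$$
The weak Ma–Trudinger–Wang condition [MTW, TW] is
$$S_w(\xi,\eta)\ge0\quad\text{whenever }w\in I^\circ\text{ and }\langle\xi,\eta\rangle=0.\tag{MTW}$$
*Nonnegative cross-curvature* means that $S_w(\xi,\eta)\geq0$ for all $\xi,\eta$.

**Previous results.** If (MTW) fails, some smooth positive densities have a potential that is not $C^1$ (Loeper [L1]; see also [V, Ch. 12]). Conversely, following [LV, FRV], the recent preprints [O1, O2] show that (MTW) implies convex injectivity domains and bi-Hölder optimal maps. Those results allow $T(x)$ to be conjugate to $x$, and they do not give higher regularity.

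Higher-order estimates, including the geometric estimate of Brendle, Léger, McCann and Rankin [BLMR], apply only once the graph of $T$ is known to avoid the cut locus. This was known in the following geometries:

- flat tori [C];
- round spheres [DL, L2], certain quotients of them [KM], and their products [FKM];
- positively curved symmetric spaces [D];
- nearly round spheres [DG, D, GY];
- manifolds with strict MTW curvature on which no minimizing geodesic has conjugate endpoints [LV].

We replace these special geometries by general conditions.

**Theorem 1.** *Assume (MTW) and at least one of the following.*

**(a)** *$n\le3$.*

**(b)** *There is a constant $C$ such that, for all $w\in I^\circ$ and all $\xi,\eta$,*
$$S_w(\xi,\eta)\ge-C\,|\langle\xi,\eta\rangle|\,|\nabla_y\nabla_\xi c|\,|\eta|.$$

**(c)** *$\dim\ker d_p\exp_x<n/2$ for all $(x,p)\in I$.*

*Then, for all smooth positive probability densities, $u$ is smooth and $T$ is a smooth diffeomorphism. There are an upper bound for $|\nabla^2u|$ and a positive lower bound for $d(T(x),\operatorname{Cut}(x))$ that depend only on $M$ and on bounds for $\|\log\rho_i\|_{C^2}$.*

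Since $|\xi|\le C|\nabla_y\nabla_\xi c|$, condition (b) follows from the condition MTW$(0,C)$ of Loeper and Villani, which has $|\xi|$ in place of $|\nabla_y\nabla_\xi c|$. Together with Loeper's theorem, we obtain the following.

**Corollary 2.**

1. *In dimensions two and three, the potential is smooth for all smooth positive densities if and only if (MTW) holds.*
2. *On every closed manifold of nonnegative cross-curvature, optimal maps between smooth positive densities are smooth diffeomorphisms.*

Kim and McCann [KM] showed that nonnegative cross-curvature is preserved by products and Riemannian submersions, and conjectured regularity for the resulting manifolds. Part 2 proves regularity for the whole curvature class.

Theorem 1 does not settle the case where $n\geq4$, (MTW) holds, and both (b) and (c) fail.

**Method.** Delanoë [D] reduced smoothness, under the strict MTW condition, to a lower bound for the Jacobian of $\exp$ along the transport. We prove such a bound. We write the Monge–Ampère equation at the midpoints of the transport geodesics, where its coefficients stay smooth even when the endpoints are conjugate. We then apply (MTW) on shortened geodesics, shortening by a different amount for each eigenvalue of the Hessian. The proof uses neither convexity of injectivity domains nor [O1, O2].

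## 2. The Hessian at the midpoint

The letter $C$ denotes positive constants that may change from line to line. In coordinate computations, norms and pairings are Euclidean.

Recall that $w\in I$ lies in $I^\circ$ exactly when $\gamma_w$ is the only minimizing geodesic between its endpoints and these endpoints are not conjugate. If $w\in I$ and $0\le t<1$, then $(x,tp)\in I^\circ$. Put
$$z=\gamma_w(\tfrac12),\qquad q=-\dot\gamma_w(1),\qquad E=\tfrac12|p|^2=\tfrac12|q|^2 .$$
The reversal $(x,p)\mapsto(y,q)$ preserves $I$ and $I^\circ$, and changes the sign of the symplectic form. A *$p$-line* is a curve $\sigma\mapsto(x,p+\sigma\eta)$. A *$q$-line* is defined in the same way in the coordinates $(y,q)$. Primes denote derivatives along such lines.

Differentiate $c=\frac12|\nabla_yc|^2$ twice in $x$, and use $d_p\exp_x(p)=\nabla_yc$. This gives the standard identity
$$(p\cdot\partial_pK-K)(\xi,\xi)=|\nabla_y\nabla_\xi c|^2\ge|\xi|^2/C.\tag{1}$$

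For $w$ near $I$ and $0\le t\le\frac14$, let $H^t(w)$ be the Hessian, at the critical point $z$, of
$$z'\longmapsto 2c(x,z')+\frac{c(z',\gamma_w(1-t))}{\frac12-t}.$$
It is smooth in $(t,w)$. Write $H=H^0$, and let $\lambda$ be the least eigenvalue of $H$.

The form $H$ is invariant under reversal and nonnegative on $I$. Its kernel consists of the midpoint values of Jacobi fields vanishing at both ends. So its nullity is the multiplicity $\dim\ker d_p\exp_x$. Applying (1) at $z$ gives
$$H^t\ge H+t/C,\qquad \|H^t-H\|_{C^2}\le Ct.\tag{2}$$

Put $A=2\nabla_x^2c(x,z)$ and $a=-2\nabla_z\nabla_xc(x,z)$. These are smooth in $w$, and $a$ is invertible. The minimum of the function defining $H^t$ is $c(x,\gamma_w(1-t))/(1-t)$. Differentiating this minimum shows that, whenever $w_t:=(x,(1-t)p)\in I^\circ$,
$$\frac{K(w_t)}{1-t}=a^T(H^t)^{-1}a-A,\qquad |\nabla_y\nabla_\xi c|(w_t)\le C|(H^t)^{-1}a\xi|.\tag{3}$$
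Broken geodesics and radial shortening are used in related ways in [CMS, O2].

Call $u$ *admissible* if $\Gamma=\operatorname{graph}(du)\subset I^\circ$ and $T=\exp\nabla u$ is a diffeomorphism. We will use the following fact.

> **(∗)** If $u\in C^1$ and $x$ minimizes $u+c(\cdot,y)$, then every minimizing geodesic from $x$ to $y$ has initial velocity $\nabla u(x)$.

Indeed, if $z$ is the midpoint of such a geodesic, then $2c(\cdot,z)+2c(z,y)$ touches $c(\cdot,y)$ from above at $x$.

If $u$ is admissible, (∗) and the injectivity of $T$ show that $x$ minimizes $u+c(\cdot,T(x))$. Hence $T$ is optimal. Moreover $B:=\nabla^2u-K$ is positive definite, because $B\ge0$ and $DT=d\exp\circ B$. The dual potential $\bar u(y)=-u(T^{-1}y)-c(T^{-1}y,y)$ is also admissible, and $\Gamma=\{q=d\bar u(y)\}$.

## 3. A maximum principle in phase space

For a symmetric matrix function $Q(w)$ and a line through $w$ with direction $\eta$, set
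$$Q[\eta;e,v]=\langle Q''e,e\rangle+4\langle Q'e,v\rangle+2\langle Qv,v\rangle .$$
This is the second derivative of $\langle Q(e+\sigma v),e+\sigma v\rangle$ along the line.

**Definition.** Let $w_0\in I$ with $\lambda(w_0)=0$. A *barrier* at $w_0$ is a smooth symmetric matrix function $Q$, of any size, defined near $w_0$. Its least eigenvalue $F$ must satisfy the following for some $C,\tau_0>0$ and all $w\in I$ near $w_0$.

- **(B1)** $F(w_0)=0$ and $F(w)\ge\lambda(w)/C$.
- **(B2)** Let $e$ be a unit eigenvector for $F(w)$, and let $\tau\in(0,\tau_0]$ with $\tau\geq F(w)$. For every $p$-line or $q$-line through $w$ with unit direction $\eta$, there is $v$ such that
$$Q[\eta;e,v]+\tau|v|^2/C\le C\tau .$$

**Proposition 3.** *Suppose that every $w_0\in I$ with $\lambda(w_0)=0$ has a barrier. For each $L$ there is $\lambda_0>0$ with the following property. If a smooth admissible potential transports $\rho_0$ to $\rho_1$ and $|\nabla\log\rho_i|\le L$, then $\lambda\ge\lambda_0$ on $\Gamma$.*

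*Proof.* **Step 1: the equation.** Use local canonical coordinates $(x,p)$ and $(y,q)$. On $\Gamma$, let $W$ be the Hessian of $u+2c(\cdot,z)$ at its critical point $x$. In coordinates, $W=D^2u+A_0(w)$ with $A_0$ smooth. Define $\bar W$ and $\bar a$ by reversal. Since $B>0$, (3) gives $W\ge a^TH^{-1}a$, and similarly for $\bar W$. Hence
$$W,\bar W\ge1/C,\qquad \operatorname{tr}W\ge 1/(C\lambda).\tag{4}$$

Differentiating $Du+2c_x(x,z)=0$ gives $W=a^T\,\partial z/\partial x$. Likewise $\bar W=\bar a^T\,\partial z/\partial y$. Conservation of mass therefore reads
$$\log\det W-\log\det\bar W=\psi(w):=\log\frac{|\det a|\,\rho_0(x)}{|\det\bar a|\,\rho_1(y)},\tag{5}$$
with the densities written in coordinates. The function $\psi$ is defined on phase space, and $|d\psi|\le C$.

**Step 2: the second derivative test.** Let $\Phi(w,e)$ be smooth, and suppose that its restriction to $\Gamma\times\mathbb R^m$ has a local minimum at $(w,e)$.

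Let $\mu_i$ and $\eta_i$ be the eigenvalues and orthonormal eigenvectors of $W$. The line $x+\sigma\mu_i^{-1/2}\eta_i$ lifts to a curve in $\Gamma$ with velocity
$$X_i=\mu_i^{1/2}(0,\eta_i)+O(\mu_i^{-1/2}).\tag{6}$$
For $n<i\le2n$, define $\mu_i,\eta_i,X_i$ in the same way from $\bar W$, in the coordinates $(y,q)$. We claim that, for arbitrary vectors $\dot e_i$,
$$\sum_{i=1}^{2n}D^2\Phi\big((X_i,\dot e_i),(X_i,\dot e_i)\big)\ge-C|d_w\Phi|.\tag{7}$$
Each Hessian here is taken in the coordinates used to define $X_i$.

The second derivative of $\Phi$ along each lifted curve, with $e$ moving linearly, is nonnegative. The sum of these derivatives is the left side of (7) plus
$$W^{ij}u_{ijl}\Phi_{p_l}+\bar W^{ij}\bar u_{ijl}\Phi_{q_l}.$$
The first-order condition $\Phi_x+D^2u\,\Phi_p=0$ says that the Hamiltonian vector $Y=(\Phi_p,-\Phi_x)$ is tangent to $\Gamma$. Since reversal is antisymplectic, the $y$-component of $Y$ is $-\Phi_q$. The last display therefore equals
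$$Y(\log\det W-\log\det\bar W)-\operatorname{tr}\big(W^{-1}dA_0(Y)\big)+\operatorname{tr}\big(\bar W^{-1}d\bar A_0(Y)\big).$$
By (4) and (5), this is $O(|d_w\Phi|)$, which proves (7).

**Step 3: choice of a point.** Suppose the proposition fails along graphs $\Gamma_j$. Pass to a Hausdorff limit $\Gamma_\infty\subset I$. The compact set $Z=\Gamma_\infty\cap\{\lambda=0\}$ is nonempty. Choose $w_0\in Z$ maximizing $E$, and a barrier $Q$ on a small closed coordinate ball $U$ about $w_0$. Put
$$\chi=E(w_0)-E+\kappa|w-w_0|^2,\qquad \varphi(s)=(1-\exp(-Ns))/N.$$
The constant $N$ will be chosen in Step 4. Fix $\kappa>0$ so small that $\chi''\le-\kappa$ along all $p$-lines and $q$-lines with unit direction in $U$. On $Z\cap U$ we have $\chi\ge\kappa|w-w_0|^2$.

By (B1) and compactness, $F+\varepsilon\varphi(\chi)>\varepsilon^2$ on $\Gamma_\infty\cap\partial U$ for all small $\varepsilon$. This function vanishes at $w_0$. So for some large $j\ge1/\varepsilon$, its minimum $m_\varepsilon$ on $\Gamma_j\cap U$ is at most $\varepsilon^2$ and is attained at an interior point $w_\varepsilon$.

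We have $F(w_\varepsilon)=O(\varepsilon)$, so every limit point of $w_\varepsilon$ lies in $Z$, where $\chi\ge0$. Together with $F\geq0$ and $m_\varepsilon\le\varepsilon^2$, this gives
$$\chi(w_\varepsilon)\to0,\qquad F(w_\varepsilon)=o(\varepsilon).\tag{8}$$

**Step 4: contradiction.** Apply (7) to
$$\Phi(w,e)=\langle Qe,e\rangle+(\varepsilon\varphi(\chi)-m_\varepsilon)|e|^2$$
at $w_\varepsilon$ and a unit eigenvector $e$ for $F(w_\varepsilon)$. Let $\delta>0$. The constants below are independent of $\delta$ and $N$, provided $\varepsilon$ is small in terms of both.

Fix $i$, drop the index, and put $\tau=\delta\varepsilon+1/\mu$. By (8), $\tau\ge F(w_\varepsilon)$. If $\tau\le\tau_0$, then (B2) gives $v$ with
$$\mu\,Q[\eta;e,v]\le(1+\delta\varepsilon\mu)(C-|v|^2/C).$$
If $\tau>\tau_0$, then $\mu\le2/\tau_0$, and $v=0$ satisfies the same inequality.

Take $\dot e=\mu^{1/2}v$, and write $\beta=\exp(-N\chi(w_\varepsilon))\in[\frac12,2]$. By (6), the corresponding term of (7) is at most
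$$\mu\,Q[\eta;e,v]+\varepsilon\mu\beta\big(\chi''-N\chi'^2+4|\chi'||v|\big)+C(1+|v|).$$
Young's inequality bounds this by
$$C+\varepsilon\mu\big(C\delta-\kappa/2+\beta(C/\delta-N)\chi'^2\big).$$
Choose $\delta$ small and then $N$ large. Each term is then at most $C-\kappa\varepsilon\mu/4$, so (7) gives $\varepsilon\operatorname{tr}W\le C$.

On the other hand, (4), (B1) and (8) give $\varepsilon\operatorname{tr}W\ge\varepsilon/(CF)\to\infty$. This is a contradiction. ∎

## 4. Barriers under hypotheses (b) and (c)

**Proposition 4.** *Assume (MTW), and let $w_0\in I$ have multiplicity $k\ge1$. If (b) holds or $k<n/2$, then $H$ is a barrier at $w_0$.*

*Proof.* (B1) is clear. By reversal, it suffices to prove (B2) for $p$-lines. Put
$$R^t=a^{-1}H^ta^{-T},\qquad R=R^0,\qquad f=a^Te.$$
Then $|f|\le C$ and $|Rf|\le C\tau$. It suffices to find $v$ with
$$R[\eta;f,v]+\tau|v|^2/C\le C\tau.\tag{9}$$
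Indeed, along the line put $e(\sigma)=a^{-T}(f+\sigma v)$. Then $|e'|+|e''|\le C(1+|v|)$, and
$$H[\eta;e,e']=R[\eta;f,v]-2\langle He,e''\rangle.$$
Since $|He|\le\tau$, (9) implies (B2).

Let $\tilde\eta,\tilde f$ be bounded vectors, let $0<t\le\frac14$, and put $\xi=R^t\tilde f$. Differentiating the inverse matrix twice in the direction $\tilde\eta$ and using (3), we get
$$\min_vR^t[\tilde\eta;\tilde f,v]=-\big\langle((R^t)^{-1})''\xi,\xi\big\rangle\le-(1-t)S_{w_t}(\xi,\tilde\eta)+C|\xi|^2.$$
By (2), $R^t[\tilde\eta;\tilde f,v]\ge R[\tilde\eta;\tilde f,v]+t|v|^2/C-Ct$. Hence there is $v$ with
$$R[\tilde\eta;\tilde f,v]+t|v|^2/C\le C(t+|\xi|^2)-(1-t)S_{w_t}(\xi,\tilde\eta).\tag{10}$$

**Suppose (b) holds.** Take $(\tilde\eta,\tilde f,t)=(\eta,f,\tau)$. Then $|\xi|\le C\tau$, and $|\nabla_y\nabla_\xi c|\le C$ by (3). Thus $S_{w_\tau}(\xi,\eta)\ge-C\tau$, and (10) gives (9).

**Suppose $k<n/2$.** We write $(\eta,f)$ as an average of two pairs to which (MTW) applies. Replacing $\eta$ by $-\eta$ if necessary, assume $\langle R^\tau f,\eta\rangle\ge0$. If equality holds, (10) and (MTW) already give (9). So assume the inequality is strict.

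Let $V$ be spanned by the eigenvectors of $R(w)$ for its $n-k$ largest eigenvalues. Near $w_0$ we have $R\ge1/C$ on $V$. Since $\dim V>\dim V^\perp$, there is a unit vector $\zeta\in V$ for which $(\partial_\zeta R)f-(\partial_\eta R)\zeta$ has no $V^\perp$-component. Here $\partial_\zeta,\partial_\eta$ are derivatives in $p$. Thus
$$(\partial_\zeta R)f-(\partial_\eta R)\zeta=R\hat v,\qquad|\hat v|\le C.\tag{11}$$
Set
$$\eta_\sigma=\eta+\sigma\zeta,\quad f_\sigma=f-\sigma\zeta,\quad t_\sigma=\tau+\kappa\sigma^2,\quad J(\sigma)=\langle R^{t_\sigma}f_\sigma,\eta_\sigma\rangle.$$
We have $0<J(0)\le C\tau$ and $|J'(0)|\le C$. On any fixed interval, $J''=-2\langle R\zeta,\zeta\rangle+O(\tau+\kappa)$.

Fix a sufficiently large interval, and then fix $\kappa$ and $\tau_0$ small. On that interval $t_\sigma\le\frac14$ and $J''\le-1/C$, and $J$ has roots $\sigma_-<0<\sigma_+$. Let $\mathbb E$ denote the weighted average over these two roots for which $\mathbb E\sigma=0$. Then $0=\mathbb EJ\le J(0)-\mathbb E\sigma^2/C$, so
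$$\mathbb E\sigma^2\le C\tau.\tag{12}$$

At each root, (MTW) and (10) give $v_\sigma$ with
$$R[\eta_\sigma;f_\sigma,v_\sigma]+(\tau+\sigma^2)|v_\sigma|^2/C\le C(\tau+\sigma^2).$$
By (11), $(\partial_{\eta_\sigma}R)f_\sigma=(\partial_\eta R)f+\sigma R\hat v+O(\sigma^2)$. Put $\tilde v_\sigma=v_\sigma+\sigma\hat v$. Completing the square gives
$$R[\eta_\sigma;f_\sigma,v_\sigma]=R[\eta;f,\tilde v_\sigma]+\ell\sigma+O\big(\sigma^2(1+|v_\sigma|)\big),$$
where $\ell$ is independent of $\sigma$ and $v_\sigma$. Therefore
$$R[\eta;f,\tilde v_\sigma]+\tau|\tilde v_\sigma|^2/C+\ell\sigma\le C(\tau+\sigma^2).$$
The left side is convex in $\tilde v_\sigma$, because $R\ge0$. Averaging and using (12) proves (9) with $v=\mathbb E\tilde v_\sigma$. ∎

## 5. Barriers in dimensions two and three

When $n\le3$, the only multiplicity not covered by Proposition 4 is $n-1$.

**Proposition 5.** *Assume (MTW) and $n\le3$. Every $w_0\in I$ of multiplicity $k=n-1$ has a barrier.*

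### Normal form

Scale the metric so that $|p_0|=1$. Choose coordinates $x=(x',x_n)$, $y=(y',y_n)$ and $z=(s,z_n)$, centered at the endpoints and midpoint of $\gamma=\gamma_{w_0}$. In each chart, the last axis is $\gamma$ parametrized by arclength, and the other axes are orthogonal to $\gamma$ at the center. Let $x_n$ and $y_n$ increase toward the midpoint. The kernel of $H(w_0)$ is then the $s$-plane.

Minimizing $2c(x,z)+2c(z,y)$ over $z_n$ gives a smooth function $G(x,y,s)\ge c(x,y)$. Phase space near $w_0$ is identified with $\{G_s=0\}$, through $p=-G_x$ and $q=-G_y$.

Put $h=G_{ss}$, a Schur complement of $H$. On $I$, the point $s$ minimizes $G(x,y,\cdot)$, and the least eigenvalue of $h$ is comparable to $\lambda$. On $I^\circ$,
$$K=G_{xs}h^{-1}G_{sx}+\text{a form that is smooth near }w_0.\tag{13}$$

Give $s$ weight $1$, give $x_n,y_n$ weight $2$, and give $x',y'$ weight $3$. After linear changes of $x'$ and $y'$,
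$$G=x_ny_n+x_ng_0(s)+y_ng_1(s)-(x'+y')\cdot s+P(s),\tag{14}$$
up to a function of $x$, a function of $y$, and terms of weight at least $5$. Here $g_0,g_1$ are positive definite quadratic forms, and $P$ is a nonnegative quartic form.

To verify (14), note that $G(0,0,\cdot)$ has a minimum with zero Hessian at $0$. So its cubic terms vanish. Let $z(s)$ be the point obtained by minimizing over $z_n$ when $x=y=0$. The gradient of $d(x_0,\cdot)^2+d(\cdot,y_0)^2$ at $z(s)$ is $O(|s|^3)$, so the two distances differ by $O(|s|^3)$. Both therefore equal $\frac12+O(|s|^3)$.

It follows that the immersion $s\mapsto-G_x(0,0,s)=2\log_{x_0}z(s)$ has Riemannian norm $1+O(|s|^3)$. This gives the terms $x_ng_0(s)-x'\cdot s$, where $g_0(s)$ is half the squared Riemannian norm of the covector $(s,0)$. The terms in $y$ follow by symmetry. Finally, $G=\frac12(1-x_n-y_n)^2$ when $x'=y'=s=0$.

Suppose that $x=0$ and $p-p_0=(\pi,\pi_n)$, with $\pi=O(r)$ and $\pi_n=O(r^2)$. Then $y=O(r^2)$, because $\ker d_{p_0}\exp=p_0^\perp$. The equations $G_s=0$ and $p=-G_x$ now give
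$$s=\pi+O(r^2),\qquad y'=O(r^3),\qquad y_n=-\pi_n-g_0(\pi)+O(r^3).\tag{15}$$
The symmetric statement holds when $y=0$.

Call a $p$-line or $q$-line through $w_0$ *transverse* if its direction is $(\eta,0)\neq0$. Along a transverse $p$-line, (15) gives at $w_0$
$$h'=0,\qquad h''(e,e)=b(\eta,e):=D^4P(\eta,\eta,e,e)-4g_0(\eta)g_1(e).\tag{16}$$
Along a transverse $q$-line, $h'=0$ and $h''(e,e)=b(e,\eta)$.

It suffices to find a smooth scalar function $F$ such that
$$F(w_0)=0,\qquad F\ge\lambda/C\ \text{ on }I\text{ near }w_0,\qquad F'=0>F''\ \text{ at }w_0\text{ on transverse lines}.\tag{17}$$
Indeed, shortening $\gamma$ by $t$ at either end gives $\lambda\ge t/C$, by (14). So the radial derivatives of $F$ in both fibers are nonzero. For large $N$, the function $F-NF^2$ is then concave along all $p$-lines and $q$-lines near $w_0$. It is a $1\times1$ barrier, with $v=0$ in (B2).

### Case 1: there is a second minimizing geodesic

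Let $\hat z$ be its midpoint and $\hat q$ its reversed final velocity. The smooth function
$$D(w)=2c(x,\hat z)+2c(\hat z,y)-E(w)$$
is nonnegative on $I$ and vanishes at $w_0$. By (15), along a transverse $p$-line,
$$D=(\hat q_n-1)g_0(\eta)\sigma^2+O(\sigma^3).$$
Here $\hat q_n<1$, because $\hat q$ is a unit covector different from $q_0$. The same argument applies to $q$-lines. Hence $F=\operatorname{tr}h+ND$ satisfies (17) for large $N$.

### The case of a unique minimizer

From now on, $\gamma$ is the only minimizer between its endpoints. Fix a small $r_0>0$. By compactness, a point $w$ sufficiently near $w_0$ belongs to $I^\circ$ provided $h(w)>0$ and $s$ is the only minimizer of $G(x,y,\cdot)$ on $\{|s|\le r_0\}$.

Let $\mathcal H$ be the image of $dh(w_0)$. It is a space of symmetric forms on $\mathbb R^k$, and it contains $g_0$ and $g_1$.

**Lemma 6.** *If $m(e,\eta)=0$ for some positive definite $m\in\mathcal H$, then $b(\eta,e)\le0$ and $b(e,\eta)\le0$.*

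*Proof.* We may assume $e\ne0$. Choose $w(\tau)=w_0+O(\tau)$ with $s=0$ and $h=\tau m+O(\tau^2)$. For its endpoints $x,y$, the function $G(x,y,\cdot)-G(0,0,\cdot)$ is $O(\tau)$ in $C^3$. At $0$ it has zero gradient and Hessian $h$. So it has a strict minimum at $0$ on a ball independent of $\tau$. Hence $w(\tau)\in I^\circ$ for small $\tau>0$.

Choose $\xi=(\tau me+O(\tau^2),0)$ so that $\ell:=G_{sx}\xi=-he$ at $w(\tau)$. Then choose a direction $(\eta,0)+O(\tau)$ orthogonal to $\xi$. Along the resulting $p$-line, $\ell',\ell''$ and $h'$ are $O(\tau)$ at $w(\tau)$, while $h^{-1}=O(1/\tau)$. By (13) and (MTW),
$$0\le-h''(e,e)-2\ell''\cdot e+2\langle h^{-1}(\ell'+h'e),\ell'+h'e\rangle+O(\tau^2)=-b(\eta,e)+O(\tau).$$
Thus $b(\eta,e)\le0$. The hypothesis is symmetric in $e$ and $\eta$, so $b(e,\eta)\le0$ as well. ∎

### Case 2: $\dim\mathcal H\ge2$

Here $k=2$. By simultaneous diagonalization, $\mathcal H$ contains all forms that are diagonal in some basis $e_1,e_2$.

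If $\delta\eta_1\eta_2<0$, then $e_1+\delta e_2$ is orthogonal to $\eta$ for some positive diagonal form. Lemma 6 and continuity give $b(\eta,e_1)\le0$ and $b(e_1,\eta)\le0$ for every $\eta$. The same holds for $e_2$.

On $I$ we have $|G_{sss}|^2\le C|h|$. This follows by Taylor expanding the inequality $G(x,y,s+t)\ge G(x,y,s)$ and letting $|t|$ decrease to $|h|^{1/2}$. Consequently, for small $\kappa>0$,
$$F=h(e_1,e_1)+h(e_2,e_2)-\kappa|G_{sss}|^2\ge\lambda/C\quad\text{on }I.$$
Along a transverse $p$-line, $F'=0$ and
$$F''=b(\eta,e_1)+b(\eta,e_2)-2\kappa|D^4P(\eta,\cdot,\cdot,\cdot)|^2.$$
All three terms are nonpositive. If the last one vanishes, the first two are negative by (16). The same argument applies to $q$-lines, so (17) holds.

### Case 3: $\dim\mathcal H=1$

Now $g_0$ and $g_1$ are proportional. Rescale $x_n$ and $y_n$ reciprocally, and change $s,x',y'$ linearly, so that (14) holds with $g_0=g_1=|s|^2$.

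**Lemma 7.** *For every unit vector $\eta$ there is $t$ with*
$$P(\eta+t)-P(\eta)-DP(\eta)t<|t|^2.$$

*Proof.* Suppose instead that, for some unit $\eta$,
$$P(\eta+t)-P(\eta)-DP(\eta)t\ge|t|^2\quad\text{for all }t.\tag{18}$$
Taking $t$ large shows that $P$ is positive definite. Taking $t$ small shows that $m:=D^2P(\eta)-2\,\mathrm{Id}\ge0$. Taking $t=-2\eta$ gives $P(\eta)\ge\frac12$, so
$$m_0:=m(\eta,\eta)=12P(\eta)-2\ge4.$$
For $e\perp\eta$, Lemma 6 gives $2m(e,e)=b(\eta,e)\le0$. Hence $m=m_0\,\eta\otimes\eta$.

Consider the $p$-lines
$$w^r(\sigma)=\big(0,\ p_0+(r\sigma\eta,-r^2)\big),$$
with $\sigma$ in a fixed compact interval and $r\to0$. By (15),
$$s=r\sigma\eta+O(r^2),\qquad y'=O(r^3),\qquad y_n=r^2(1-\sigma^2)+O(r^3).$$
Since $P$ is positive definite, all minimizers of $G(0,y,\cdot)$ are $O(r)$. Moreover, smoothly on compact sets of $t$,
$$\frac{G(0,y,s+rt)-G(0,y,s)}{r^4}\longrightarrow(1-\sigma^2)|t|^2+P(\sigma\eta+t)-P(\sigma\eta)-DP(\sigma\eta)t .$$
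By (18) and homogeneity, the limit is at least $|t|^2$. Hence $w^r(\sigma)\in I^\circ$ for small $r$.

The vector $\xi=\partial_{x_n}$ is orthogonal to the direction of these lines. By (MTW), $K(w^r(\sigma))(\xi,\xi)$ is convex in $\sigma$. Now
$$G_{sx_n}=2r\sigma\eta+O(r^2),\qquad h=r^2(2\,\mathrm{Id}+\sigma^2m)+O(r^3).$$
By (13), these convex functions converge to a constant plus
$$\frac{4\sigma^2}{2+m_0\sigma^2}.$$
This function is bounded and nonconstant, so it cannot be convex on $\mathbb R$. ∎

The radial test vector $\xi$ is used in a similar way in [O1, §3].

By compactness, Lemma 7 holds with $t$ bounded and with right side $(1-3\kappa)|t|^2$, for some $\kappa\in(0,\frac13)$. Put
$$\alpha=\frac{\operatorname{tr}G_{ss}(x,y,0)}{2k},\qquad\varrho^2=|x|^2+|y|^2,\qquad\mathcal E=\varrho^2+\varrho|s|+|s|^3.$$
The equation $G_s=0$ gives $x'+y'=O(\mathcal E)$. Since $\mathcal H=\mathbb R\,\mathrm{Id}$, it follows that
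$$G_{ss}(x,y,\tilde s)=2\alpha\,\mathrm{Id}+D^2P(\tilde s)+O(\mathcal E)\qquad\text{for }|\tilde s|\le C|s|.\tag{19}$$

Let $w\in I$ with $s\ne0$, and let $t$ correspond to $\eta=s/|s|$. Integrating (19) twice, the inequality $G(x,y,s+|s|t)\ge G(x,y,s)$ gives
$$\alpha+(1-3\kappa)|s|^2+C\mathcal E\ge0.$$
When $s=0$, the same inequality follows from $h\ge0$. Hence, for large $N$,
$$F:=\alpha+(1-\kappa)|s|^2+N\varrho^2\ge\kappa|s|^2+\varrho^2\quad\text{on }I\text{ near }w_0.$$
Since $\alpha\le F$, (19) gives $\operatorname{tr}h\le CF$, and so $\lambda\le CF$. By (15), $F=-\kappa\sigma^2|\eta|^2+O(\sigma^3)$ along transverse lines of either kind. This proves (17), and with it Proposition 5. ∎

## 6. Proof of Theorem 1

By Propositions 3–5, every smooth admissible solution has its graph in the compact set $\{w\in I:\lambda\ge\lambda_0\}$. By (3), $K$ extends smoothly to a neighborhood of this set. In coordinates, with $K_{ij}=-c_{x_ix_j}$, the equation is
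$$\log\det B=\Psi(x,Du),\qquad B_{ij}=u_{ij}-K_{ij}(x,Du).$$
The $C^2$ norm of $\Psi$ is controlled by $M$ and $\|\log\rho_i\|_{C^2}$.

**Second derivative bound.** We use the Pogorelov computation of Trudinger and Wang [TW], with $E$ as the only auxiliary function.

Let $\Lambda$ be the largest eigenvalue of $B$. At a maximum point of $\log\Lambda+NE$, take normal coordinates in which $B$ is diagonal and $B_{11}=\Lambda$. We may assume $\Lambda\ge1$. The function $\log(B_{11}/g_{11})+NE$ also has a local maximum there. Put
$$\Theta=\sum_iB^{ii},\qquad\mathcal L=B^{ij}(\partial_{ij}-K_{ij,p_l}\partial_l)-\Psi_{p_l}\partial_l.$$
Differentiating the equation once and twice gives
$$\mathcal Lu_l=B^{ij}K_{ij,x_l}+\Psi_{x_l},$$
$$\mathcal Lu_{11}=B^{ii}B^{jj}(\partial_1B_{ij})^2+\Lambda^2B^{ii}K_{ii,p_1p_1}+O(\Lambda^2+\Lambda\Theta).$$
The first identity implies $\mathcal L(K_{11})=O(\Lambda+\Theta)$. By (MTW), $K_{ii,p_1p_1}\ge0$ for $i>1$, and the term with $i=1$ is $O(\Lambda)$. Hence
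$$\mathcal LB_{11}\ge\frac{(\partial_1B_{11})^2}{\Lambda^2}+\frac2\Lambda\sum_{i>1}B^{ii}(\partial_1B_{1i})^2-C\Lambda(\Lambda+\Theta).$$
Since $\partial_iB_{11}=\partial_1B_{1i}+O(\Lambda)$, we conclude that
$$\mathcal L\log(B_{11}/g_{11})\ge-C(\Lambda+\Theta).\tag{20}$$

Next,
$$\mathcal LE=\operatorname{tr}B+B^{ij}\Big(p_lK_{ij,x_l}+(K^2)_{ij}+\tfrac12\partial_{ij}g^{kl}\,p_kp_l\Big)+O(1).$$
Differentiate $c=\frac12g^{kl}c_kc_l$ twice in $x$, and use $Kp=-p$. This shows that the bracket equals $(p\cdot\partial_pK-K)_{ij}$. By (1), $\mathcal LE\ge(\Lambda+\Theta)/C-C$.

For large $N$, this inequality and (20) bound $\Lambda$ at the maximum point, and hence everywhere. The equation then gives $1/C\le B\le C$. The Evans–Krylov and Schauder estimates [GT, Chs. 6 and 17] now bound all derivatives of $u$ in terms of the smooth data.

**Continuity method.** Consider transport from $(1-t)\rho_1+t\rho_0$ to $\rho_1$. Let $\mathcal T\subset[0,1]$ be the set of $t$ for which there is a smooth admissible solution. It contains $0$, with $u=0$.

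Admissibility is an open condition in $C^2$. At a smooth solution with source density $\rho$, the map $u\mapsto T^*(\rho_1\,d\mathrm{vol})$ has linearization
$$\phi\longmapsto\operatorname{div}(\rho B^{-1}\nabla\phi).$$
This is an isomorphism from $C^{2,1/2}/\mathbb R$ onto the mean-zero functions in $C^{0,1/2}$. The implicit function theorem and elliptic regularity show that $\mathcal T$ is open.

If $t_j\in\mathcal T$ converge, the estimates give a subsequence of normalized solutions converging smoothly to a solution $u$. Its map $T$ is a diffeomorphism, because the derivatives of $T_j$ and $T_j^{-1}$ are uniformly bounded. Its transport geodesics are minimizing, and their endpoints are nonconjugate because $\lambda\ge\lambda_0$. Each $x$ still minimizes $u+c(\cdot,T(x))$, so by (∗) these geodesics are the only minimizers between their endpoints. Thus $u$ is admissible, and $\mathcal T$ is closed.

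Therefore $1\in\mathcal T$. By uniqueness [Mc], the resulting smooth diffeomorphism is the optimal map.

**Distance from the cut locus.** Consider any sequence of normalized solutions with bounded $\|\log\rho_i\|_{C^2}$. The second derivative bound gives a subsequence converging in $C^1$. As above, $\lambda\ge\lambda_0$ and (∗) show that the limiting graph lies in $I^\circ$. So all these graphs lie in one compact subset of $I^\circ$, which gives the uniform distance from the cut locus. ∎
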